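\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=2pt}

\newcommand{\define}[1]{{\bfseries\itshape #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\im}{im}

\title[Totally nonnegative equivariant compactifications]{The totally nonnegative part of every normal equivariant compactification of $G$ is a regular CW complex}
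\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal $G\times G$-equivariant compactification of a connected reductive group $G$. We decompose the totally nonnegative part of $X$ into cells, and show that every cell closure is semialgebraically homeomorphic to a closed ball. In particular, so is the totally nonnegative part of every orbit closure. For the wonderful compactification, this strengthens theorems of Evens--Karp and He--Xie. The proof uses the flows of individual Chevalley generators and does not need the Poincar\'e conjecture. It also applies to complete quadrics and to the compactified space of electrical networks.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

\noindent Let $G$ be a complex connected reductive group. An \emph{equivariant compactification} of $G$ is a complete variety $X$ containing $G$ as a dense open subset, such that left and right multiplication extend to an action of $G\times G$ on $X$. We call $X$ \emph{locally linear} if it is covered by stable open subsets which embed equivariantly in projectivized $G\times G$-modules. Every normal $X$ is locally linear, by a theorem of Sumihiro \cite{Sum74}. The best known example is the wonderful compactification of a semisimple group of adjoint type \cite{DP83}.

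The \emph{totally nonnegative part} $X_{\ge0}$ is the Euclidean closure in $X$ of Lusztig's semigroup $G_{>0}$ \cite{Lus94}. For the wonderful compactification, He \cite{He04} decomposed $X_{\ge0}$ into cells, and Evens and Karp \cite{EK26} proved that its intersection with each orbit closure is homeomorphic to a closed ball. Independently, He and Xie \cite{HX26} proved the stronger statement that He's cells form a regular CW complex, as conjectured by Galashin, Karp, and Lam \cite{GKL22b}.

Our main result extends regularity to all reductive groups and all their locally linear compactifications, and shows that the homeomorphisms can be chosen semialgebraic:

\begin{theorem}\label{main}
Let $X$ be a locally linear \textup(for example, normal\textup) equivariant compactification of $G$.
\begin{enumerate}
\item The sets \eqref{cell} partition $X_{\ge0}$. The closure of each of them is a union of such sets, and is semialgebraically homeomorphic to a closed ball, with the given set as its interior. In particular, $X_{\ge0}$ is a regular CW complex.
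\item For every $G\times G$-orbit $O$, the set $\overline O\cap X_{\ge0}$ is the closure of a single cell, of dimension $\dim_\C O$. In particular, $X_{\ge0}$ is semialgebraically homeomorphic to a closed ball.
\end{enumerate}
\end{theorem}

We do not assume that $X$ is smooth, projective, or toroidal. Local linearity cannot be dropped: the nodal cubic is an equivariant compactification of $\C^\times$ whose totally nonnegative part is a circle. Nor can the homeomorphisms be made bi-Lipschitz, even for $\PGL_2$ (see Section~\ref{sec:example}).

\subsection{Motivation}
The expectation that totally positive spaces are regular CW complexes goes back to Fomin and Shapiro \cite{FS00}. It was confirmed for links in unipotent groups by Hersh \cite{Her14}, for partial flag varieties in \cite{GKL22b}, and for Kac--Moody flag varieties by Bao and He \cite{BH24}. The model for these results is the nonnegative part of a complete toric variety, which is a ball with one cell for each torus orbit (see Roth \cite{Rot25} for the non-projective case).

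Equivariant compactifications bring the toric and flag examples together. When $G$ is a torus they are complete toric varieties, and their closed orbits in general are products of two partial flag varieties. Theorem~\ref{main} thus contains the regularity theorems of both \cite{GKL22b} and \cite{HX26} (see Remark~\ref{special_cases}). As far as we know, its semialgebraic conclusion is new in those cases too. It says that the cell closures are piecewise linear (PL) balls in their natural triangulations, which is in general stronger than being topological balls.

\subsection{Proof technique}
Evens and Karp use one contractive flow, in the sense of \cite{GKL22a}, to reduce to the local structure at a totally positive point of the closed orbit. That flow does not preserve most cell closures. We use instead the flows of the individual Chevalley generators, and proceed in two steps:
\begin{enumerate}[label=(\arabic*)]
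\item We prove a criterion for regularity (Theorem~\ref{criterion}). If a flow sweeps cells $D$ and $A$ onto cells $D^+$ and $A^+$ of one dimension more, then the local structure of $A$ and $A^+$ along $D$ can be read off from that of $A^+$ along $D^+$. This permits a descending induction on $\dim D$.
\item We show that in each orbit, every cell except the largest can be swept in this way. Along the largest cell, $X_{\ge0}$ is a product with an explicit cone, which starts the induction.
\end{enumerate}
Building cells one generator at a time is a standard device \cite{Lus94,Rie99,MR04}, and the use of a cocharacter to produce a cone comes from \cite{FS00}. The uniqueness of semialgebraic links is also used in \cite{EK26}. The new topological ingredient is Lemma~\ref{graph}.

\begin{remark}
The proofs in \cite{GKL22b,HX26} embed charts in Kac--Moody flag varieties, and then use shellability of the face poset and the generalized Poincar\'e conjecture. We use none of these tools, nor the results of those papers. On the other hand, \cite{HX26} describes the face poset for the wonderful compactification and proves that it is shellable, which we do not do.
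\end{remark}

\subsection{Outline of the paper}
Section~\ref{sec:background} collects background. Section~\ref{sec:cellular} proves the topological criterion, and Section~\ref{sec:flows} applies it to prove Theorem~\ref{main}. Section~\ref{sec:further} proves regularity for compactified quasi-split symmetric spaces and for electrical networks.

\section{Background}\label{sec:background}

\subsection{Algebraic groups}
Fix opposite Borel subgroups $B_\pm$ with unipotent radicals $U_\pm$, and let $T=B_+\cap B_-$. Let $\alpha_i$ ($i\in I$) be the simple roots. Fix a pinning, given by homomorphisms $\phi_i:\SL_2\to G$, and put
\[
x_i(t)=\phi_i\!\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad
y_i(t)=\phi_i\!\begin{pmatrix}1&0\\t&1\end{pmatrix},\quad
\alpha_i^\vee(t)=\phi_i\!\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\quad
\dot s_i=\phi_i\!\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
For $v$ in the Weyl group $W$, we define $\dot v$ using any reduced word. If $v\alpha_j=\alpha_i$, then $\dot v^{-1}\phi_i(\cdot)\dot v=\phi_j(\cdot)$. Let $g\mapsto g^\tr$ be the anti-automorphism which fixes $T$ pointwise and exchanges $x_i(t)$ with $y_i(t)$. It satisfies $\dot v^\tr=\dot v^{-1}$.

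For $J\subseteq I$, let $P_J\supseteq B_+$ be the standard parabolic subgroup, $L_J$ its Levi subgroup, and $w_J$ the longest element of $W_J$. Let $W^J$ be the set of minimal representatives of $W/W_J$. Its maximum in the left weak order is $w^J:=w_0w_J$, where $w_0=w_I$. If $v\in W^J$ and $i\in I$, then either $s_iv\in W^J$, or $s_iv=vs_j$ and $v\alpha_j=\alpha_i$ for some $j\in J$.

\subsection{Total positivity}
Let $v\le w$, and choose a reduced word $(i_1,\dots,i_n)$ for $w$. Start with $v_n=v$ and let $k$ decrease from $n$ to $1$. If $v_ks_{i_k}<v_k$, set $v_{k-1}=v_ks_{i_k}$ and $g_k=\dot s_{i_k}$. Otherwise set $v_{k-1}=v_k$ and $g_k=y_{i_k}(t_k)$ with $t_k>0$. This ends with $v_0=e$, and we let
\[
G_{v,w}\subseteq U_-\dot v\cap B_+\dot wB_+
\]
be the set of all resulting products $g_1\cdots g_n$. The sets $G_{e,w}$ do not depend on the word.

Let $T_{>0}$ be the identity component of $T(\R)$. Put $U_-^{>0}=G_{e,w_0}$, $U_+^{>0}=(U_-^{>0})^\tr$, and $G_{>0}=U_-^{>0}T_{>0}U_+^{>0}$. By \cite[Sections 2 and 4]{Lus94}, $G_{>0}$ is open in $G(\R)$, and its closure in $G$ is the monoid
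\[
G_{\ge0}=\bigsqcup_{w,w'\in W}G_{e,w}\,T_{>0}\,G_{e,w'}^\tr.
\]
The image $(G/P_J)_{>0}$ of $U_-^{>0}$ in $G/P_J$ is open in the real points, and $G_{e,w^J}$ maps homeomorphically onto it. Its closure is denoted $(G/P_J)_{\ge0}$.

Let $R_{v,w}=(B_-\dot vB_+\cap B_+\dot wB_+)/B_+$, which is empty unless $v\le w$, and let $R^{>0}_{v,w}=R_{v,w}\cap(G/B_+)_{\ge0}$. For $v\le w$, the set $R^{>0}_{v,w}$ is a connected component of $R_{v,w}(\R)$ \cite{Rie99}. Moreover, $(t_k)\mapsto g_1\cdots g_nB_+$ is a homeomorphism from $\R_{>0}^{\ell(w)-\ell(v)}$ onto it \cite[Theorem 11.3]{MR04}.

\begin{lemma}\label{flags}
Let $v\le w$ and $i\in I$.
\begin{enumerate}
\item If $s_iw>w$, then $(t,F)\mapsto y_i(t)F$ is a bijection $\R_{>0}\times R^{>0}_{v,w}\to R^{>0}_{v,s_iw}$. If $v\not\le s_iw$, then $y_i(\R)$ preserves $R^{>0}_{v,w}$.
\item If $s_iv<v$, then $(t,F)\mapsto x_i(t)F$ is a bijection $\R_{>0}\times R^{>0}_{v,w}\to R^{>0}_{s_iv,w}$. If $s_iv\not\le w$, then $x_i(\R)$ preserves $R^{>0}_{v,w}$.
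\item Every element of $U_-^{>0}U_+^{>0}$ maps $(G/P_J)_{\ge0}$ into $(G/P_J)_{>0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first claim of (i), use a word for $s_iw$ beginning with $i$. For the second, $y_i(t)R_{v,w}\subseteq R_{v,w}\cup R_{v,s_iw}=R_{v,w}$, so $y_i(\R)$ preserves each component of $R_{v,w}(\R)$. The Chevalley involution exchanges $x_i$ with $y_i$, preserves the totally nonnegative Borel subgroups \cite[Theorem 8.7]{Lus94}, and takes $R_{v,w}$ to $R_{ww_0,vw_0}$. This gives (ii). Hence for $t>0$, applying $x_i(t)$ replaces $v$ by $\min(v,s_iv)$, and applying $y_i(t)$ replaces $w$ by $\max(w,s_iw)$. This gives (iii).
\end{proof}

\subsection{Equivariant compactifications}\label{sec:compactifications}
The facts in this subsection are standard (see Timashev \cite{Tim03}), but we derive them in the form we need. If $V$ is a $G$-module such that $G\to\PGL(V)$ is injective, let $X_V$ be the closure of $G$ in $\mathbb P(\End V)$.

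Every locally linear $X$ is covered by stable open subsets of varieties $X_V$. Indeed, embed a stable open subset of $X$ in $\mathbb P(E)$. After twisting $E$ by a character, the identity of $G$ is represented by a vector fixed by the diagonal subgroup. Decompose $E$ into irreducible summands $\Hom(V_\mu,V_\lambda)$. By Schur's lemma, each nonzero component of this vector is a multiple of an identity map, and we take $V$ to be the sum of the corresponding modules $V_\lambda$.

Choose a nondegenerate symmetric form on $V$ for which $g^\tr$ is adjoint to $g$. Taking adjoints extends $g\mapsto g^\tr$ to $X_V$.

\begin{lemma}\label{base_point}
Each orbit $O$ of $X_V$ contains a unique point $z$ of the form $\lim_{t\to\infty}\xi(t)$, with $\xi$ a dominant cocharacter of $T$. It is the class of the projection onto a sum $V_z$ of weight spaces, along the other weight spaces. Put
\[
J=\{i\in I: x_i(1)z\ne z\},\qquad K=\{i\in I:y_i(1)z=z\},\qquad S=J\cup K.
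\]
\begin{enumerate}
\item The stabilizer of $V_z$ is $P_S$, and $\xi$ can be chosen with centralizer $L_S$. In particular, $L_S$ commutes with $z$.
\item The sets $J$ and $K$ are disjoint, and no edge of the Dynkin diagram joins them.
\item The unipotent radical $N$ of $P_J$ and the groups $\phi_k(\SL_2)$, $k\in K$, act trivially on $V_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $G=G_cTG_c$ for a maximal compact subgroup $G_c$, so $O$ meets the toric variety $\overline T$. Hence $O$ contains the projection $z$ onto the weight spaces lying in some face of the weight polytope. Choose $\xi$ which attains its maximum on exactly this face. Summing over the stabilizer of the face in $W$, we may assume that $\xi$ and the face have the same stabilizer. Conjugating by $W$, we may assume that $\xi$ is dominant, with stabilizer $W_{S'}$.

Then $V_z$ is the top eigenspace of $\xi$. So $P_{S'}$ preserves $V_z$, and its unipotent radical acts trivially on $V_z$. No larger parabolic subgroup preserves $V_z$, since its Weyl group would preserve the face. It follows that $S=S'$, and that $K$ indexes the simple factors of $L_S$ acting trivially on $V_z$. This proves (i)--(iii). Finally, $O$ determines the $G$-orbit of $V_z$ in the Grassmannian, and this orbit has only one $B_+$-fixed point. This gives uniqueness.
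\end{proof}

We call $z$ the \define{base point} of $O$. The definitions of $z$, $J$, and $K$ do not involve $V$, so they make sense for any orbit of $X$. We write $\overline L$ for the image of $L_S$ in $\PGL(V_z)$. It is a reductive group with a pinning indexed by $J$.

\subsection{Semialgebraic topology}
From now on all sets and maps are semialgebraic, and $\cong$ denotes a semialgebraic homeomorphism. We regard a complete complex variety as a compact subset of some $\R^d$, using a partition of unity. A \define{cell} is a set $\cong\R^n$, and a \define{ball} is a set $\cong[0,1]^n$. A \define{manifold} is a set which is locally $\cong$ to an open subset of a ball. The \define{interior} of a manifold is the complement of its manifold boundary.

Besides the triangulation theorem \cite[Theorem 9.2.1]{BCR98}, we use three results.
\begin{enumerate}[label=(S\arabic*)]
\item\label{hardt} \cite[Theorem 9.3.2]{BCR98} Given a continuous map $\R^d\to\R^k$ and finitely many subsets of $\R^d$, there is a finite partition of $\R^k$ such that the map is a trivial fibration over each part, compatibly with the subsets.
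\item\label{links} \cite[Proposition 1]{CK92} Let $Y$ be locally compact and $p\in Y$. A \define{radius} at $p$ is a continuous function $r\ge0$ on a compact neighborhood of $p$ which vanishes only at $p$. For small $\eps>0$, the \define{link} $r^{-1}(\eps)$ is independent of $r$ and $\eps$ up to $\cong$.
\item\label{haupt} \cite{SY84} Compact polyhedra which are semialgebraically homeomorphic are PL homeomorphic.
\end{enumerate}
By \ref{hardt}, a neighborhood of $p$ is a cone over the link. So $Y$ is a manifold near $p$ if and only if the link, once triangulated, is a PL sphere or ball. In particular, triangulated manifolds are PL manifolds. If the suspension of a polyhedron is a PL sphere or ball, then so is the polyhedron, being the link of a suspension point. We obtain \define{cancellation}: $Y\times\R^k$ is a manifold near $(p,0)$ if and only if $Y$ is a manifold near $p$, and interior points correspond.

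\section{Cellular flows}\label{sec:cellular}

\noindent In this section we prove our criterion for regularity (Theorem~\ref{criterion}).

\subsection{Regular points}
Let $A\subseteq\R^d$. We call $p\in\R^d$ \define{regular for $A$} if it has an open neighborhood $\mathcal U$ such that $\overline A\cap\mathcal U$ is a (possibly empty) manifold with interior $A\cap\mathcal U$. The remaining points form the \define{singular set} $\Sigma(A)\subseteq\overline A$. It is semialgebraic, because it is a union of open simplices in a triangulation compatible with $A$. If $A$ is a cell, then $A$ is locally closed, so $\Sigma(A)\cap A=\varnothing$.

\begin{lemma}\label{basic}~
\begin{enumerate}
\item A compact manifold whose interior is a cell is a ball.
\item Let $\varphi:\R^d\to\R^k$ be continuous, and put $A_c=A\cap\varphi^{-1}(c)$. For all $c$ outside a set of dimension less than $k$, we have $\overline{A_c}=\overline A\cap\varphi^{-1}(c)$ and $\Sigma(A_c)=\Sigma(A)\cap\varphi^{-1}(c)$.
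\item Let $r$ be a radius at $p\in\overline A\setminus A$, and suppose that all other points near $p$ are regular for $A$. Then $p$ is regular for $A$ if and only if $A\cap r^{-1}(\eps)$ is a cell for all small $\eps>0$.
\end{enumerate}
\end{lemma}

Part (i) is a special case of Shiota's uniqueness theorem \cite[Theorem 1]{Shi13}.

\begin{proof}
(i) Triangulate the manifold $M$, of dimension $n\ge1$. By the PL collar theorem, $M\cup(\partial M\times[0,1))\cong\R^n$. Passing to one-point compactifications gives $M\cup\operatorname{cone}(\partial M)\cong S^n$, so this polyhedron is a PL sphere by \ref{haupt}. The cone is the star of a vertex, hence a PL ball. The closure $M$ of its complement is a PL ball by Newman's theorem \cite[Corollary 3.13]{RS72}.

(ii) Apply \ref{hardt} and cancellation over the interiors of the $k$-dimensional parts.

(iii) By (ii), the link $\Lambda=\overline A\cap r^{-1}(\eps)$ is a compact manifold with interior $A\cap r^{-1}(\eps)$. If $p$ is regular, then it is a boundary point of a manifold, so $\Lambda$ is a ball by \ref{links}. Conversely, if the interior of $\Lambda$ is a cell, then $\Lambda$ is a ball by (i). By \ref{hardt}, near $p$ the set $\overline A$ is the cone over $\Lambda$, and $A$ is the cone over its interior with the apex removed. So $p$ is regular.
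\end{proof}

The next lemma is the inductive step. Note that $h$ need not extend continuously to $\overline Z$.

\begin{lemma}\label{graph}
Let $Z\subseteq\R^d$, let $h:Z\to\R$ be continuous, and put
\[
A=\{(u,t)\in Z\times\R:t=h(u)\},\qquad A^+=\{(u,t)\in Z\times\R:t>h(u)\}.
\]
Suppose that every point $(u,t)$ of $\Sigma:=\Sigma(A)\cup\Sigma(A^+)$ satisfies
\begin{equation}\label{lowest}
u\notin Z\qquad\text{and}\qquad (u,t')\notin\overline{A^+}\ \text{ for all }t'<t.
\end{equation}
Then $\Sigma$ is empty.
\end{lemma}

\begin{proof}
Suppose that $\Sigma$ has dimension $k\ge0$. Since $\Sigma\subseteq\overline{A^+}$, the projection to $\R^d$ is injective on $\Sigma$. So there is a coordinate projection $\varphi:\R^d\to\R^k$ under which the image of $\Sigma$ has dimension $k$. Replace $Z$ by $Z\cap\varphi^{-1}(c)$, for a generic point $c$ of this image. By Lemma~\ref{basic}(ii), this preserves \eqref{lowest} and makes $\Sigma$ finite and nonempty. After a translation, $(0,0)\in\Sigma$.

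Apply \ref{hardt} to the map $q(u,t)=(|u|,t)$ and the sets $A$ and $A^+$. The boundaries of the parts have dimension at most one. Therefore, for a large integer $m$ and a small $\eps_0>0$, each of the two horns
\[
H_\pm=\{(\delta,t):0<\delta<|t|^{m-1},\ 0<\pm t<\eps_0\}
\]
lies in a single part, and $q$ is trivial over it. The fibers of $A$ and $A^+$ over $H_-$ are empty, because by \eqref{lowest} they are empty for fixed $t<0$ and small $\delta$. For small $\eps>0$, put
\[
E=\{u\in Z:|u|=\eps^m,\ h(u)<\eps\}.
\]
Since $(\eps^m,-\eps)\in H_-$, we have $h>-\eps$ on $E$.

We claim that $E$ is a cell. The point $(0,\eps)$ lies in $\overline{A^+}\setminus A^+$, and it is not in $\Sigma$. By Lemma~\ref{basic}(ii), it lies in the closure of the slice $A^+\cap\{t=\eps\}$ and is regular for this slice. By Lemma~\ref{basic}(iii), the fiber of $A^+$ over $(\delta,\eps)$ is a cell for small $\delta$. By triviality over $H_+$, so is the fiber over $(\eps^m,\eps)$, which is $E$.

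Now consider the radius $r(u,t)=\max(|u|^{1/m},|t|)$ at the origin. The set $r^{-1}(\eps)$ is the preimage under $q$ of the polygonal arc
\[
(0,\eps)\to(\eps^m,\eps)\to(\eps^m,-\eps)\to(0,-\eps).
\]
Since $0\notin Z$, neither $A$ nor $A^+$ has points over the endpoints of the arc, so we discard these endpoints. The remaining open arc is homeomorphic to its open middle side $\{\eps^m\}\times(-\eps,\eps)$, by a map which is the identity except on two terminal subarcs lying in $H_\pm$. We lift this map using the trivializations. Since $h>-\eps$ on $E$, we get
\begin{align*}
A\cap r^{-1}(\eps)&\cong\{(u,t):u\in E,\ t=h(u)\}\cong E,\\
A^+\cap r^{-1}(\eps)&\cong\{(u,t):u\in E,\ h(u)<t<\eps\}\cong E\times\R.
\end{align*}
Both are cells, so the origin is regular for $A$ and $A^+$ by Lemma~\ref{basic}(iii). This is a contradiction.
\end{proof}

\subsection{The criterion}
In this subsection $X$ is any complete complex variety, possibly reducible, and $Y\subseteq X$ is a set partitioned into finitely many cells. A \define{flow} is an algebraic action $\gamma$ of the additive group on $X$, of which we use only real times. With respect to $\gamma$, a cell $C$ of the partition is
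\begin{itemize}[itemsep=2pt]
\item a \define{source} if $(t,p)\mapsto\gamma(t)p$ is a bijection from $\R_{>0}\times C$ onto a cell $C^+$ of the partition;
\item \define{swept} if $C=D^+$ for a source $D$;
\item \define{invariant} if $\gamma(t)C=C$ for all $t\in\R$.
\end{itemize}
The bijection in the first case is a homeomorphism, by invariance of domain. We call $\gamma$ \define{cellular} if every cell has one of these three types.

\begin{lemma}\label{exit}
Let $\gamma$ be cellular, so that $\gamma(t)Y\subseteq Y$ for $t\ge0$.
\begin{enumerate}
\item If $p$ lies in a source, then $\gamma(-t)p\notin Y$ for all $t>0$.
\item If $x\in X$ and $\gamma(t)x\in Y$ for all $t>0$, then $x\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t>0$, the set $\gamma(t)Y$ lies in the swept and invariant cells. These are mapped into themselves by $\gamma(t)$, so they are not sources. This gives (i). In (ii), the point $\gamma(1)x$ lies in an invariant or a swept cell. In the first case we are done. In the second, $\gamma(1)x=\gamma(s)p$ with $p$ in a source. Part (i) forces $s\ge1$, so $x=\gamma(s-1)p\in Y$.
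\end{proof}

We call a cell $D$ \define{conical} if there are an open union of cells $\Omega\subseteq Y$, a closed set $\Gamma\subseteq\R^d$, and a homeomorphism $\Omega\cong D\times\Gamma$ with the following properties. It takes $D$ to $D\times\{0\}$. It takes every other cell $C\subseteq\Omega$ to a product $D\times C_\Gamma$, where $C_\Gamma$ meets each small sphere about $0$ in a cell. For instance, a cell which is open in $Y$ is conical.

\begin{theorem}\label{criterion}
Suppose that $Y$ is closed, and that every cell is either conical or a source for some cellular flow. Then the closure of every cell $C$ is a union of cells, and is a ball with interior $C$.
\end{theorem}

When this conclusion holds, we say that $Y$ is \define{semialgebraically regular}.

\begin{proof}
We first show that if a cell $D$ meets $\overline C$, then $D\subseteq\overline C$. We use descending induction on $\dim D$. The claim is clear if $D$ is conical, so let $D$ be a source for a cellular flow $\gamma$. By Lemma~\ref{exit}(i), $C$ is not invariant, so $C\in\{A,A^+\}$ for some source $A$. Suppose that $\gamma(t_k)a_k\to p\in D$, with $t_k>0$ and $a_k\in A$. Then $t_k\to0$, since otherwise $\gamma(-\eps)p\in Y$ for some $\eps>0$. Hence $D\cap\overline{A^+}=D\cap\overline A$. Applying $\gamma(1)$ to a point of this set shows that $D^+$ meets $\overline{A^+}$. By induction $D^+\subseteq\overline{A^+}$. So $D\subseteq\overline{A^+}$, and therefore also $D\subseteq\overline A$.

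By Lemma~\ref{basic}(i), it remains to show that no cell has a singular point. Suppose otherwise, and choose cells $C,D$ and a point $p\in D\cap\Sigma(C)$ with $\dim D$ maximal. Then $C\ne D$. Let $\mathcal U$ be a neighborhood of $p$ which meets only cells whose closures contain $p$. By the first paragraph, all of these cells other than $D$ have larger dimension than $D$. Hence
\begin{equation}\label{only_D}
\Sigma(C')\cap\mathcal U\subseteq D\quad\text{for every cell }C'.
\end{equation}
If $D$ is conical, then by \eqref{only_D} and cancellation, all nonzero points near $0$ are regular for $C_\Gamma$. So is $0$, by Lemma~\ref{basic}(iii). Thus $p$ is regular for $C$, a contradiction.

So $D$ is a source for a cellular flow $\gamma$, and again $C\in\{A,A^+\}$ for a source $A$. We straighten the flow near $p$. Since $p$ is not fixed, there is a regular function near $p$ whose real part $f$ vanishes at $p$ and has positive derivative along the flow. For a small $a>0$ and a small open neighborhood $\Theta$ of $p$ in $f^{-1}(0)$, the map $(u,t)\mapsto\gamma(t)u$ identifies the box $\Theta\times(-a,a)$ with an open subset of $\mathcal U$. By Lemma~\ref{exit}(i), we may shrink $\Theta$ so that $\gamma(-a/2)\Theta$ is disjoint from $Y$.

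Every point of $A^+$ in the box then flows back to $A$ without leaving the box. So in the box, $A$ is the graph of a function $h:Z\to(-a,a)$ with $Z\subseteq\Theta$, and $A^+$ is the region strictly above it. The function $h$ is continuous, since $a-h(u)$ is the first coordinate of $\gamma(a)u\in A^+\cong\R_{>0}\times A$.

Suppose that $A=D$, so that $C=D^+$. The cells in $\overline C\setminus C$ have dimension at most $\dim D$, so only $D$ among them meets $\mathcal U$. In the box we therefore have $\overline C=D\cup D^+\cong Z\times[0,1)$, where $Z$ is homeomorphic to an open subset of $D$. Thus $p$ is regular for $C$, a contradiction.

Suppose that $A\ne D$. The trajectory through a point of $D$ lies outside $Y$ at negative times and in $D^+$ at positive times, so it never meets $A$. With \eqref{only_D}, this shows that all singular points of $A$ and $A^+$ in the box satisfy \eqref{lowest}. Embed the locally compact set $\Theta$ as a closed subset of some $\R^d$, and identify $(-a,a)$ with $\R$ by an increasing homeomorphism. Lemma~\ref{graph} shows that $p$ is regular for $C$, which is again a contradiction.
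\end{proof}

\section{Flows on $X$}\label{sec:flows}

\noindent We now verify the hypotheses of Theorem~\ref{criterion} for $X_{\ge0}$. Until Section~\ref{sec:proof}, we assume that $X=X_V$. We fix an orbit $O$, and use the notation $z,V_z,J,K,S,N,\overline L$ of Section~\ref{sec:compactifications}. We also fix $\xi$ as in Lemma~\ref{base_point}(i).

\subsection{Algebraic preliminaries}
For $v,v'\in W^J$ and $w,w'\in W^K$ with $v\le w$ and $v'\le w'$, define
\begin{equation}\label{cell}
C_O(v,w;v',w'):=G_{v,w}\,T_{>0}\,z\,G_{v',w'}^\tr\subseteq O.
\end{equation}
Since $v\in W^J$, we have $B_+\cap\dot v^{-1}U_-\dot v\subseteq N$. Consequently,
\begin{equation}\label{lift}
\text{for $g\in U_-\dot v$, the coset $gN$ depends only on the flag $gB_+$.}
\end{equation}
Left multiplication by $N$ fixes $Tz$ pointwise. So for $a\in T_{>0}$, $g\in U_-\dot v$, and $g'\in U_-\dot v'$, we may write
\[
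[F,a,F']:=g\,az\,g'^\tr,\qquad\text{where $F=gB_+$ and $F'=g'B_+$.}
\]
In particular, \eqref{cell} does not depend on the choice of reduced words.

\begin{lemma}\label{parametrization}
The sets \eqref{cell} are pairwise disjoint cells, and $(F,az,F')\mapsto[F,a,F']$ is a homeomorphism
\[
R^{>0}_{v,w}\times T_{>0}z\times R^{>0}_{v',w'}\to C_O(v,w;v',w').
\]
\end{lemma}

\begin{proof}
Write $w=w_1w_2$ with $w_1\in W^S$ and $w_2\in W_J$, and concatenate reduced words. Since $v\in W^J$, we have $G_{v,w}=G_{v,w_1}G_{e,w_2}$. Doing the same for $w'$, we can write a point of \eqref{cell} as
\[
x=g\,(nan'^\tr z)\,g'^\tr,\qquad g\in G_{v,w_1},\ g'\in G_{v',w_1'},\ n\in G_{e,w_2},\ n'\in G_{e,w_2'}.
\]
The Schubert cells of $G/B_+$ indexed by $W^S$ map isomorphically onto the Schubert cells of $G/P_S$. So $\im x=gV_z$ determines $v$, $w_1$, and $g$. Likewise $\im x^\tr$ determines $v'$, $w_1'$, and $g'$. We then recover the image of $nan'^\tr$ in $\overline L$, whose Gaussian decomposition determines $n$, $az$, and $n'$, and hence $w_2$ and $w_2'$. Each step is continuous on \eqref{cell}. Finally, $T_{>0}z$ is the positive part of a maximal torus of $\overline L$, so it is a cell.
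\end{proof}

The largest of these cells is
\[
O_{>0}:=C_O(e,w^K;e,w^K)=U_-^{>0}\,T_{>0}\,z\,U_+^{>0}.
\]
Its dimension is $2\dim_\C G/P_S+\dim_\C\overline L=\dim_\C O$. It lies in $X_{\ge0}$, since $z=\lim_{t\to\infty}\xi(t)$.

\subsection{Construction of the cellular flows}
Let $Y_O$ be the union of the cells \eqref{cell} in $O$.

\begin{proposition}\label{cellular}
Left and right multiplication by $x_i(t)$ and by $y_i(t)$ are cellular flows for $Y_O$. Every cell other than $O_{>0}$ is a source for one of them.
\end{proposition}

\begin{proof}
Transposition exchanges $(v,w)$ with $(v',w')$, so it suffices to treat left multiplication. We claim that the type of $C=C_O(v,w;v',w')$ is given by the following table, where $k\in K$ and $j\in J$. In the situations not listed, $C$ is invariant.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c|c|c|c}
&\text{flow}&\text{case}&\text{source if}&\text{label of }C^+&\text{swept if}\\\hline
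\text{(a)}&y_i&s_iw\in W^K&s_iw>w&w\mapsto s_iw&v\le s_iw<w\\
\text{(b)}&y_i&s_iw=ws_k&vs_k<v&v\mapsto vs_k&v<vs_k\le w\\
\text{(c)}&x_i&s_iv\in W^J&s_iv<v&v\mapsto s_iv&v<s_iv\le w\\
\text{(d)}&x_i&s_iv=vs_j&w's_j>w'&w'\mapsto w's_j&w's_j<w'
\end{array}
\]
The new labels in (b) and (d) are allowed because $W_J$ and $W_K$ commute. The last column follows from the two before it; in (d) we use that $v'\le w's_j$, as $v'\in W^J$. Rows (a) and (c) show that $C$ is a source for some flow unless $(v,w)=(e,w^K)$. So it remains to verify the sources and the invariant cells.

(a) We have $y_i(t)[F,a,F']=[y_i(t)F,a,F']$, so this is Lemma~\ref{flags}(i).

(b) Here $(t,g)\mapsto y_i(t)gB_+$ is a bijection $\R_{>0}\times G_{v,w}\to R^{>0}_{v,ws_k}$. We use a word for $ws_k$ ending in $k$, and note that $\phi_k(\SL_2)$ fixes $Tz$ pointwise. If $vs_k<v$, then $G_{v,ws_k}=G_{vs_k,w}\dot s_k$. By \eqref{lift}, $y_i(t)g\,az=g_1az$, where $(t,g)\mapsto g_1$ is a bijection onto $G_{vs_k,w}$. Thus $C$ is a source, as claimed.

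Suppose instead that $v<vs_k\not\le w$, and fix $t>0$. Now $G_{v,ws_k}=G_{v,w}\,y_k(\R_{>0})$. So $y_i(t)g\,az=g_1az$, where $g_1\in G_{v,w}$ has the same image as $y_i(t)g$ in $G/P_{\{k\}}$. In $G/P_{\{k\}}$, consider the intersection of the $B_+$-orbit of $\dot w$ with the $B_-$-orbit of $\dot v$. It is stable under $y_i$, because $s_iw=ws_k$. It is also the isomorphic image of $R_{v,w}\cup R_{vs_k,w}=R_{v,w}$. Hence $y_i(\R)$ preserves the image of the component $R^{>0}_{v,w}$. So $g\mapsto g_1$ is a bijection of $G_{v,w}$, and $C$ is invariant.

For (c) and (d), write $g\in G_{v,w}$ as $g=n\,y_i(c)\,\dot v$, where $c\in\R$ and $n$ lies in the unipotent radical of $P_{\{i\}}^\tr$. This radical is normalized by $\phi_i(\SL_2)$. Let $F=gB_+$. We use the identities
\begin{align}
x_i(t)y_i(c)\dot s_i&=y_i(1/t)\,\alpha_i^\vee(t)\,x_i(-c-1/t)&&(t\ne0),\label{sl2a}\\
x_i(t)y_i(c)&=y_i\big(\tfrac c{1+tc}\big)\,\alpha_i^\vee(1+tc)\,x_i\big(\tfrac t{1+tc}\big)&&(1+tc\ne0).\label{sl2b}
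\end{align}
If $1+tc=0$, then $x_i(t)y_i(c)\in B_-\dot s_i$. So when $s_iv>v$, the flag $x_i(t)F$ lies in $R_{v,w}$ if and only if $1+tc\ne0$. In this situation Lemma~\ref{flags}(ii) gives $c\ge0$, with $c=0$ if $s_iv\not\le w$. By connectedness, $x_i(t)F\in R^{>0}_{v,w}$ whenever $1+tc>0$.

(c) Let $u=\min(v,s_iv)$. The positive root $u^{-1}\alpha_i$ is made negative by $s_iu\in W^J$, so $\dot u^{-1}x_i(\C)\dot u\subseteq N$. If $s_iv<v$ and $t>0$, then \eqref{sl2a} gives
\[
x_i(t)[F,a,F']=[x_i(t)F,\ \dot u^{-1}\alpha_i^\vee(t)\dot u\,a,\ F'].
\]
If $s_iv\not\le w$, then $c=0$, and $x_i(t)[F,a,F']=[x_i(t)F,a,F']$ for all $t\in\R$. In both cases the claim follows from Lemma~\ref{flags}(ii).

(d) Let $w's_j>w'$. The points $g\,az\,(g'y_j(s))^\tr$, with $g'\in G_{v',w'}$, form $C$ when $s=0$. When $s>0$, they form $C':=C_O(v,w;v',w's_j)$. Since $\dot v^{-1}\phi_i\dot v=\phi_j$ and $x_j$ commutes with $z$, the identity \eqref{sl2b} gives, for $1+tc>0$,
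\[
x_i(t)\cdot g\,az\,(g'y_j(s))^\tr
=g_t\,\alpha_j^\vee(1+tc)\,az\,\Big(g'y_j\Big(s+\frac{t}{\alpha_j(a)(1+tc)}\Big)\Big)^{\!\tr}.
\]
Here $g_t\in U_-\dot v$ represents $x_i(t)F\in R^{>0}_{v,w}$. Taking $s=0$ shows that $x_i(t)C\subseteq C'$ for $t>0$. Since $c\ge0$, the function $t/(1+tc)$ takes every negative value on $\{t<0:1+tc>0\}$. So every point of $C'$ flows back to $C$. The resulting surjection $\R_{>0}\times C\to C'$ is injective because $C\cap C'=\varnothing$.
\end{proof}

In particular, every cell in $O$ lies in the closure of $O_{>0}$, so $Y_O\subseteq X_{\ge0}$.

\subsection{Topological preliminaries}
Let $X_0\subseteq X$ be the open set of points $x$ such that $zxz$ is invertible on $V_z$. It is stable under $B_-$ on the left and $B_+$ on the right, and it contains $G_{>0}$. Identify $G/P_S$ with the orbit of $V_z$ in the Grassmannian. The map
\[
\pi(x)=(xV_z,\ x^\tr V_z)
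\]
is continuous on $X_0$ and sends $G_{>0}$ into $(G/P_S)_{>0}^2$. So it sends $X_0\cap X_{\ge0}$ into $(G/P_S)_{\ge0}^2$.

Let $M$ be the set of points of $X_0$ which commute with $z$, that is, $M=\pi^{-1}(V_z,V_z)$. Every $x\in\pi^{-1}((G/P_S)_{>0}^2)$ can be written uniquely and continuously as
\[
x=q\,m\,q'^\tr,\qquad q,q'\in G_{e,w^S},\quad m\in M.
\]
Let $\rho(x)\in\PGL(V_z)$ be the restriction of $m$ to $V_z$. The set
\[
\Omega_1:=X_{\ge0}\cap\pi^{-1}\big((G/P_S)_{>0}^2\big)
\]
is open in $X_{\ge0}$, and $G_{>0}$ is dense in it. Since $\rho(G_{>0})=\overline L_{>0}$, we have $\rho(\Omega_1)\subseteq\overline L_{\ge0}$.

For the wonderful compactification, the next result is due to He \cite{He04}.

\begin{proposition}\label{exhaustion}
We have $O\cap X_{\ge0}=Y_O$.
\end{proposition}

\begin{proof}
Let $x\in O\cap X_{\ge0}$. We first claim that $\im x$ and $\im x^\tr$ lie in $(G/P_S)_{\ge0}$. If $x\in X_0$, then they are the components of $\pi(x)$. In general, $gxg'\in X_0$ for all $(g,g')$ in a nonempty Zariski open subset of $G\times G$. This subset contains points of $G_{>0}^2$ arbitrarily close to the identity, so the claim follows by taking a limit.

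Now let $g,g'\in U_-^{>0}U_+^{>0}$ and $x_1=gxg'^\tr$. By Lemma~\ref{flags}(iii), we have $x_1=qmq'^\tr$ with $q,q'\in G_{e,w^S}$ and $\im m=\im m^\tr=V_z$. Thus $m=zmz\in M$, and $x_1\in\Omega_1$. Since $\rho(x_1)\in\overline L_{\ge0}$, we get $m\in G_{e,u}T_{>0}zG_{e,u'}^\tr$ for some $u,u'\in W_J$. So $x_1\in C_O(e,w^Su;e,w^Su')$.

We have shown that a fixed sequence of cellular flows, applied for arbitrary positive times, takes $x$ into $Y_O$. Lemma~\ref{exit}(ii) removes these flows one at a time, starting with the last. Hence $x\in Y_O$.
\end{proof}

\begin{proposition}\label{conical}
The cell $O_{>0}$ is conical in $X_{\ge0}$.
\end{proposition}

\begin{proof}
Let $\Omega=\{x\in\Omega_1:\rho(x)\in\overline L_{>0}\}$, which is open in $X_{\ge0}$. We first write $\Omega$ as a product. Let $T''=\{a\in T_{>0}:az=z\}$. Let $T'$ be its orthogonal complement in $T_{>0}$, with respect to a rational $W$-invariant inner product on cocharacters. For $k\in K$ we have $\alpha_k^\vee(\R_{>0})\subseteq T''$, so $T'$ commutes with $\phi_k(\SL_2)$. Let $M_1\subseteq M$ consist of the points whose restriction to $V_z$ is scalar. Normalizing this scalar to be $1$, we regard $M_1$ as a closed subset of the vector space $\End(\ker z)$, with $z$ as the origin.

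We have $\overline L_{>0}\cong G_{e,w_J}\times T'\times G_{e,w_J}$ and $G_{e,w^K}=G_{e,w^S}G_{e,w_J}$. Therefore
\begin{equation}\label{product}
G_{e,w^K}\times T'\times M_1\times G_{e,w^K}\to X,\qquad(n,a,m,n')\mapsto n\,a\,m\,n'^\tr
\end{equation}
is a topological embedding, whose image meets $X_{\ge0}$ in $\Omega$. The image contains $G_{>0}$, which is cut out by the condition $m\in G_{e,w_K}T''G_{e,w_K}^\tr$. Let $\Gamma$ be the closure of this last set in $M_1$. Then $\Omega$ is cut out by $m\in\Gamma$, and $O_{>0}$ by $m=z$. Thus $\Omega\cong O_{>0}\times\Gamma$.

Now let $C=C_{O_1}(v,w;v',w')$ be a cell meeting $\Omega$. Let $z_1$ and $J_1$ be the base point and the set $J$ for $O_1$. Take $x=g\,az_1\,g'^\tr\in C\cap\Omega$. Then $\dot v\,az_1\,\dot v'^{-1}\in X_0$, so $z_1$ is injective on $\dot v'^{-1}V_z$. This subspace is a sum of weight spaces, so it lies in $V_{z_1}$. It is stable under every $x_i$: for $i\notin J_1$ because $x_i$ acts trivially on $V_{z_1}$, and for $i\in J_1$ because $v'\alpha_i>0$. It is therefore a $B_+$-stable translate of $V_z$, so it equals $V_z$. We conclude that $V_z\subseteq V_{z_1}$, that $J\subseteq J_1$, and that $v'\in W_S\cap W^J=W_K$. By symmetry, $v\in W_K$.

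It follows that $\pi(x)=(gV_z,g'V_z)$. Write $w=w_1w_2w_3$ with $w_1\in W^S$, $w_2\in W_J$, and $w_3\in W_K$, and concatenate reduced words. Then $g\in G_{v_1,w_1}L_S$ for some $v_1\le w_1$, and $gV_z\in(G/P_S)_{>0}$ forces $(v_1,w_1)=(e,w^S)$. Since $v\in W_K$, this gives
\[
G_{v,w}=G_{e,w^S}\,G_{e,w_2}\,G_{v,w_3},
\]
and similarly for $(v',w')$. Next, $\rho(x)\in\overline L_{>0}$ forces $w_2=w_2'=w_J$. Hence $C$ is the subset of the image of \eqref{product} cut out by
\begin{equation}\label{cone_cell}
m\in C_\Gamma:=G_{v,w_3}\,T''z_1\,G_{v',w_3'}^\tr.
\end{equation}
Since $C\subseteq X_{\ge0}$, we get $C\subseteq\Omega$ and $C\cong O_{>0}\times C_\Gamma$.

If $O_1=O$, then $w_3=w_3'=e$ and $C=O_{>0}$. Otherwise $C_\Gamma$ does not contain the origin. By Lemma~\ref{parametrization}, $C_\Gamma\cong G_{v,w_3}\times T''z_1\times G_{v',w_3'}$. The group $\xi(\R_{>0})\subseteq T''$ is central in $L_S$, so it acts only on the middle factor $T''z_1\cong\R_{>0}^b$, by translations. On $\End(\ker z)$, written in a weight basis, $\xi(t)$ multiplies each matrix entry by a negative power of $t$. So each nonzero orbit meets each sphere about the origin exactly once. The intersection of $C_\Gamma$ with such a sphere is therefore homeomorphic to the orbit space $G_{v,w_3}\times\R_{>0}^{b-1}\times G_{v',w_3'}$, which is a cell.
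\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{sec:proof}
Let $X$ be locally linear. Each orbit $O$ has a stable open neighborhood $X'$ which is also open in some $X_V$, and the cells \eqref{cell} do not depend on this choice. By Lemma~\ref{parametrization} and Proposition~\ref{exhaustion}, they partition $X_{\ge0}$. By Proposition~\ref{cellular}, every cell not of the form $O_{>0}$ is a source for a flow which is cellular on all of $X_{\ge0}$. The neighborhood $\Omega$ of Proposition~\ref{conical} lies in $X'$, because each of its cells has $O_{>0}$ in its closure. So $O_{>0}$ is conical, and Theorem~\ref{criterion} proves (i).

For (ii), every cell in $O$ lies in $\overline{O_{>0}}$. So it suffices to show that $O\subseteq\overline{O_1}$ implies $O_{>0}\subseteq\overline{(O_1)_{>0}}$. We may work in $X_V$. Let $z_1$ be the base point of $O_1$. The open set $X_0$ meets $O_1$, and $B_-z_1B_+$ is dense in $O_1$ by Lemma~\ref{base_point}. Hence $z_1\in X_0$, that is, $V_z\subseteq V_{z_1}$. Then $z=\lim_{t\to\infty}\xi(t)z_1$, so $U_-^{>0}T_{>0}zU_+^{>0}$ lies in the closure of $U_-^{>0}T_{>0}z_1U_+^{>0}$. \qed

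\begin{remark}\label{special_cases}
For the wonderful compactification we always have $K=\varnothing$, and
\[
C_O(v,w;v',w')\subseteq B_+\dot wz\dot v'^{-1}B_+\cap B_-\dot vz\dot w'^{-1}B_-.
\]
Distinct labels give distinct pairs of Borel orbits \cite{Spr02}. So our cells are the nonempty intersections of these strata with $X_{\ge0}$, which are the cells of \cite{He04,HX26}.

For $X_V$ with $V$ irreducible, the closed orbit has $J=\varnothing$, and $P_K$ is the stabilizer of the highest weight line. Its cells are the products of two of the usual cells of $(G/P_K)_{\ge0}$. Taking the second factor to be a point shows that $(G/P_K)_{\ge0}$ is semialgebraically regular. For example, the closure of every positroid cell is a PL ball.
\end{remark}

\subsection{Example: $\PGL_n$}\label{sec:example}
Let $G=\PGL_n$, and let $X$ be the projective space of $n\times n$ matrices. The orbit of matrices of rank $r$ has $z=\operatorname{diag}(1,\dots,1,0,\dots,0)$, with $J=\{1,\dots,r-1\}$ and $K=\{r+1,\dots,n-1\}$. For $n=2$ this is the wonderful compactification. In the chart of matrices $\left(\begin{smallmatrix}a&1\\c&d\end{smallmatrix}\right)$, the set $X_{\ge0}$ is given by
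\[
a,d\ge0,\qquad0\le c\le ad.
\]
Left multiplication by $y_1(t)$ fixes $a$ and $\Delta=ad-c$, and adds $t$ to $d$. The origin is a source. So is the cell $A=\{c=0,\ a,d>0\}$, and $A^+=G_{>0}$. In the notation of Lemma~\ref{graph}, $A$ is the graph of $h(a,\Delta)=\Delta/a$ on $Z=\R_{>0}^2$, which has no continuous extension to the origin. The set $E$ is the open arc $0<\Delta<\eps a$ of a small circle.

The part of $X_{\ge0}$ within distance $\eps$ of the origin has volume $O(\eps^4)$. So this three-dimensional ball is not bi-Lipschitz equivalent to a Euclidean ball, and it is not a smooth submanifold with corners.

\section{Further applications}\label{sec:further}

\subsection{Symmetric spaces}
Let $\sigma$ be an automorphism of $G$ which preserves the pinning and satisfies $\sigma^2=1$. We allow $\sigma=1$. Put $\iota(g)=\sigma(g)^\tr$. Then $\theta(g)=\iota(g)^{-1}$ is a quasi-split involution, and $g\mapsto g\,\iota(g)$ embeds $G/G^\theta$ in $G$. This identifies the totally positive part of $G/G^\theta$, in the sense of Bao \cite{Bao26}, with the fixed set $G_{>0}^\iota$.

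\begin{theorem}\label{symmetric}
Let $X$ be as in Theorem~\ref{main}, and suppose that $\iota$ extends to $X$. Then $X_{\ge0}^\iota$ is the closure of $G_{>0}^\iota$. It is semialgebraically regular, its cells being the fixed sets $C^\iota$ of the $\iota$-stable cells $C$ of $X_{\ge0}$. In particular, it is a ball.
\end{theorem}

For the wonderful compactification of $\PGL_n$ and $\sigma=1$, this is the totally nonnegative part of the variety of complete quadrics. We do not treat involutions which are not quasi-split.

\begin{proof}
The map $\iota$ permutes the base points, and $\iota[F,a,F']=[\sigma F',\sigma a,\sigma F]$. So it permutes the cells. A cell $C$ is stable exactly when $O$ is stable and $(v',w')=(\sigma v,\sigma w)$. In that case $C^\iota\cong R^{>0}_{v,w}\times(T_{>0}z)^\iota$ is a cell.

Let $\gamma$ be one of the left flows of Proposition~\ref{cellular}, and let $\gamma'=\iota\gamma\iota$ be the corresponding right flow. They commute, and $\gamma(t)\gamma'(t)$ is a flow on $X^\iota$. For a stable cell, $\gamma$ and $\gamma'$ fall in the same row of the table and give the same type. Within each row, neither flow changes an entry of the label on which the conditions for the other depend. So the stable cells which are not invariant come in pairs $C,C^{++}$, with a bijection
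\[
\R_{>0}^2\times C\to C^{++},\qquad(t,t',p)\mapsto\gamma(t)\gamma'(t')p.
\]
In these coordinates $\iota$ acts by $(t,t',p)\mapsto(t',t,\iota p)$. Taking fixed points shows that $\gamma\gamma'$ is cellular for $X_{\ge0}^\iota$. It also shows that $C^\iota$ is a source for such a flow unless $C=O_{>0}$.

Let $O$ be stable. In the proof of Proposition~\ref{conical}, choose the inner product to be $\sigma$-invariant, and replace $\xi$ by $\xi+\sigma\xi$, which has the same limit and centralizer. Then $\iota$ permutes the sets \eqref{cone_cell}, and it acts on $\Omega$ by $(n,a,m,n')\mapsto(\sigma n',\sigma a,\iota m,\sigma n)$. Hence $\Omega^\iota\cong O_{>0}^\iota\times\Gamma^\iota$. For a stable cell $C$ we have $C_\Gamma^\iota\cong G_{v,w_3}\times(T''z_1)^\iota$, and $\xi$ translates the second factor. As before, $O_{>0}^\iota$ is conical, so Theorem~\ref{criterion} applies.

Finally, each $C^\iota$ lies in the closure of some $O_{>0}^\iota$. Since $z=\lim_{t\to\infty}\xi(t)$ and $\xi$ is $\sigma$-invariant, $O_{>0}^\iota$ lies in the closure of $G_{>0}^\iota$.
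\end{proof}

\subsection{Electrical networks}
Lam's compactified space $E_n$ of circular planar electrical networks has also been expected to be a regular CW complex; see \cite[Section 9]{GP20}. We use the following facts from \cite[Sections 2, 4, and 5]{Lam18}, with indices taken modulo $2n$.
\begin{itemize}[itemsep=2pt]
\item The space $E_n$ is a closed subset of $\operatorname{Gr}(n-1,2n)$, partitioned into cells $E_\tau$ indexed by the matchings $\tau$ of $2n$ points on a circle. The cell of the antipodal matching is open in $E_n$.
\item Draw $\tau$ with no strand crossing itself and no two strands crossing twice. Any such drawing is the medial graph of a critical cactus network, with one edge for each crossing. Its positive edge weights parametrize $E_\tau$ bijectively.
\item There are unipotent one-parameter groups $u_i(t)$ which act, for $t>0$, by adjoining a boundary spike of weight $1/t$ or a boundary edge of weight $t$. This adds a crossing next to the endpoints $i$ and $i+1$.
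\end{itemize}

\begin{theorem}\label{electrical}
For $n\ge2$, the decomposition $E_n=\bigsqcup_\tau E_\tau$ is semialgebraically regular.
\end{theorem}

\begin{proof}
If the strands of $\tau$ at $i$ and $i+1$ are distinct and do not cross, then the enlarged network is still critical, so $E_\tau$ is a source for $u_i$. If they cross, then $E_\tau$ is swept from the matching in which these two endpoints are exchanged. If $i$ is matched with $i+1$, then the new edge is a loop or a pendant edge, so $u_i$ fixes $E_\tau$ pointwise. Thus $u_i$ is cellular.

Suppose that $E_\tau$ is a source for no $u_i$. Then $i$ is never matched with $i+1$, since the strands at $i+1$ and $i+2$ would be distinct and would not cross. So all neighboring strands cross. Lift $\tau$ to the bijection $\tilde\tau$ of $\mathbb Z$ with $i<\tilde\tau(i)<i+2n$. The crossings say that $\tilde\tau$ is increasing, so $\tilde\tau(i)=i+n$. Hence $E_\tau$ is open, and therefore conical. Theorem~\ref{criterion} now applies.
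\end{proof}

\begin{thebibliography}{GKL22b}

\bibitem[Bao26]{Bao26} H.~Bao, \emph{Total positivity and symmetric spaces}, arXiv:2606.25516.

\bibitem[BH24]{BH24} H.~Bao and X.~He, \emph{Product structure and regularity theorem for totally nonnegative flag varieties}, Invent. Math. \textbf{237} (2024).

\bibitem[BCR98]{BCR98} J.~Bochnak, M.~Coste, and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem[CK92]{CK92} M.~Coste and K.~Kurdyka, \emph{On the link of a stratum in a real algebraic set}, Topology \textbf{31} (1992), 323--336.

\bibitem[DP83]{DP83} C.~De Concini and C.~Procesi, \emph{Complete symmetric varieties}, in Invariant theory, Lecture Notes in Math. 996, Springer, 1983, 1--44.

\bibitem[EK26]{EK26} S.~Evens and S.~N.~Karp, \emph{The totally nonnegative wonderful compactification of $G$ is a ball}, arXiv:2610.32745.

\bibitem[FS00]{FS00} S.~Fomin and M.~Shapiro, \emph{Stratified spaces formed by totally positive varieties}, Michigan Math. J. \textbf{48} (2000), 253--270.

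\bibitem[GKL22a]{GKL22a} P.~Galashin, S.~N.~Karp, and T.~Lam, \emph{The totally nonnegative Grassmannian is a ball}, Adv. Math. \textbf{397} (2022).

\bibitem[GKL22b]{GKL22b} P.~Galashin, S.~N.~Karp, and T.~Lam, \emph{Regularity theorem for totally nonnegative flag varieties}, J. Amer. Math. Soc. \textbf{35} (2022), 513--579.

\bibitem[GP20]{GP20} P.~Galashin and P.~Pylyavskyy, \emph{Ising model and the positive orthogonal Grassmannian}, Duke Math. J. \textbf{169} (2020), 1877--1942.

\bibitem[He04]{He04} X.~He, \emph{Total positivity in the De Concini--Procesi compactification}, Represent. Theory \textbf{8} (2004), 52--71.

\bibitem[HX26]{HX26} X.~He and K.~Xie, \emph{Regularity of totally nonnegative wonderful compactification}, arXiv:2610.16332.

\bibitem[Her14]{Her14} P.~Hersh, \emph{Regular cell complexes in total positivity}, Invent. Math. \textbf{197} (2014), 57--114.

\bibitem[Lam18]{Lam18} T.~Lam, \emph{Electroid varieties and a compactification of the space of electrical networks}, Adv. Math. \textbf{338} (2018), 549--600.

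\bibitem[Lus94]{Lus94} G.~Lusztig, \emph{Total positivity in reductive groups}, in Lie theory and geometry, Progr. Math. 123, Birkh\"auser, 1994, 531--568.

\bibitem[MR04]{MR04} B.~R.~Marsh and K.~Rietsch, \emph{Parametrizations of flag varieties}, Represent. Theory \textbf{8} (2004), 212--242.

\bibitem[Rie99]{Rie99} K.~Rietsch, \emph{An algebraic cell decomposition of the nonnegative part of a flag variety}, J. Algebra \textbf{213} (1999), 144--154.

\bibitem[Rot25]{Rot25} M.~Roth, \emph{Homeomorphism type of the non-negative part of a complete toric variety}, arXiv:2504.12894.

\bibitem[RS72]{RS72} C.~P.~Rourke and B.~J.~Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem[Shi13]{Shi13} M.~Shiota, \emph{O-minimal Hauptvermutung for polyhedra II}, arXiv:1310.5489.

\bibitem[SY84]{SY84} M.~Shiota and M.~Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. \textbf{286} (1984), 727--750.

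\bibitem[Spr02]{Spr02} T.~A.~Springer, \emph{Intersection cohomology of $B\times B$-orbit closures in group compactifications}, J. Algebra \textbf{258} (2002), 71--111.

\bibitem[Sum74]{Sum74} H.~Sumihiro, \emph{Equivariant completion}, J. Math. Kyoto Univ. \textbf{14} (1974), 1--28.

\bibitem[Tim03]{Tim03} D.~A.~Timashev, \emph{Equivariant compactifications of reductive groups}, Sb. Math. \textbf{194} (2003), 589--616.

\end{thebibliography}

\end{document}
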